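\documentclass{amsart}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\magn}{mag}
\DeclareMathOperator*{\hocolim}{hocolim}

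\title{Stability in the cohomology of $\mathrm{GL}$-varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every family of complex varieties defined functorially inside a space of tensors on $\C^n$ satisfies homological stability as $n$ grows, with the optimal slope $2$. Its compactly supported cohomology stabilizes both in low degrees and near the top degree. We also show that the total dimension of this cohomology grows at most polynomially, and that the motivic class is given for large $n$ by a finite exact formula. The proofs rest on Draisma's noetherianity theorem and on the shift theorem of Bik, Draisma, Eggermont and Snowden. We deduce stability results for forms of given strength and tensors of given rank, and we improve a theorem of Chen on irreducible polynomials.
\end{abstract}

\maketitle

\section*{Introduction}

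Let $P$ be a polynomial functor on complex vector spaces, such as $\Sym^d$ or $V\mapsto V^{\otimes d}$. A \emph{closed subset} $X\subset P$ is a family of Zariski closed sets $X(V)\subset P(V)$ which is preserved by all linear maps $V\to W$. These are the affine $\GL$-varieties of \cite{BDES}. A difference of two closed subsets is called \emph{locally closed}, and a finite union of such differences is called \emph{constructible}. The tensors of a given rank and the forms of a given strength are examples. Every constructible subset gives a sequence of spaces
$$X_0\subset X_1\subset X_2\subset\cdots,\qquad X_n=X(\C^n),$$
with the Euclidean topology. We prove that all these sequences are homologically stable, in several senses. The precise statement is Theorem~\ref{main}.

\subsection*{Stability in the number of variables}
Much of the algebraic geometry of a closed subset is known to be uniform in $n$. This includes its set-theoretic equations \cite{Dra}, its parametrizations \cite{BDES}, its dimension \cite{BDD} and its singular locus \cite{CDD}. As far as we know, the corresponding problem for the topology of $X_n$ has been solved only for particular families.

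The best understood one is the space of irreducible polynomials of degree $d$ in $n$ variables. Carlitz \cite{Car} showed that the leading terms of their number over $\mathbb F_q$ stabilize with $n$, and Hyde \cite{Hyd} showed the same for the lowest terms. Chen \cite{Che} proved topological versions of both statements, using unique factorization. For tensors, Comon, Lim, Qi and Ye \cite{CLQY} computed homotopy groups in small rank, and left the higher homotopy groups in rank $r\geq 4$ as an open question.

A general $X$ has no analogue of unique factorization, and $X_n$ is usually singular. Moreover, its points need not come from subspaces of $\C^n$ of bounded dimension, so one cannot reduce to bundles over Grassmannians. We show that all the phenomena above hold nevertheless. Write $\ell(P)$ for the largest number of rows of a partition occurring in $P$, write $\LL$ for the class of the affine line, and put
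$$\mathcal R=K_0(\mathrm{Var}_\C)\big[\LL^{-1},\ (\LL^i-1)^{-1}\ (i\geq1)\big].$$

\begin{thmalpha}\label{main}
Let $X$ be a nonempty constructible subset of a polynomial functor $P$.
\begin{enumerate}
\item There is a $k$ such that $X_n\to X_{n+1}$ is $(2(n-k)+1)$-connected for all $n\geq k$.
\item If $X$ is locally closed, the restriction $H^i_c(X_{n+1};\Z)\to H^i_c(X_n;\Z)$ is an isomorphism for $i\leq 2(n-\ell(P))$.
\item If $X$ is locally closed and $\delta(n)=\dim X_n$, there is a $c$ such that, for $n\geq c$,
$$H_c^{2\delta(n)-i}(X_n;\Z)\cong H_c^{2\delta(n+1)-i}(X_{n+1};\Z)\qquad\text{for } i\leq 2(n-c).$$
If moreover $X$ is open in an irreducible closed subset, its intersection cohomology satisfies $IH^i(X_n;\Q)\cong IH^i(X_{n+1};\Q)$ for $i\leq n-c$.
\item There are $c_1,\dots,c_s\in\mathcal R$ and integer-valued polynomials $p_1,\dots,p_s$ such that, for all large $n$,
$$[X_n]=c_1\LL^{p_1(n)}+\dots+c_s\LL^{p_s(n)}\quad\text{in }\mathcal R.$$
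\item If $X$ is locally closed, there is a $C$ such that $\sum_i\dim H^i_c(X_n;\mathbb F)\leq Cn^C$ for all $n\geq1$ and all fields $\mathbb F$.
\end{enumerate}
\end{thmalpha}

The slope $2$ in the first three parts is optimal, as the example $X_n=\C^n\setminus 0$ shows. The range in (2) does not depend on $X$. For irreducible polynomials it is $i\leq 2n-2$ with integer coefficients, where \cite{Che} has slope $\frac{2}{d-1}$ with rational coefficients. For comparison with (5), the general bounds on Betti numbers of varieties are exponential in $\dim P(\C^n)$. The constants in (3), (4) and (5) come from noetherian induction, and we do not make them explicit.

\subsection*{Outline and strategy}
There are three steps.
\begin{enumerate}
\item A tensor which does not lie in a closed subset stays outside it after a linear projection to $\C^n$, except for a set of projections of codimension about $n$. General position then gives parts (1) and (2). This step is elementary once noetherianity is known.
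\item The shift theorem says that $X_{n+1}\to X_n$ is a bundle of affine spaces over a nonempty open set. The complement of this set may have bounded codimension, and then it contributes to the top cohomology. We show that the projection is a \emph{topological} bundle outside a subset of codimension about $n$. This gives part (3).
\item We parametrize an irreducible closed subset $X$ by a polynomial functor $A$ which is as small as possible. We show that the general fiber of the evaluation map $\Map(A,X)\times A\to X$ agrees, up to affine spaces, with the group $\Aut(A)$. Dividing by this group and arguing by induction on $A$ gives parts (4) and (5).
\end{enumerate}
The last section contains the applications to polynomials and tensors.

\subsection*{Related works}
Our main tools come from \cite{BDES}, where mapping spaces and minimal parametrizations are used to classify generalized orbits. Lemmas~\ref{linear}, \ref{drop} and \ref{goodlocus} are variants of results of that paper, and we include proofs of the forms that we need. That theory is continued in \cite{BDES2} and, for singular loci, in \cite{CDD,CDS}. The use of generic linear projections to prove connectivity statements is classical. The main new points here are the local triviality statement of Proposition~\ref{bundle} and the description of the fibers in Lemma~\ref{fiber}.

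\subsection*{Notations}
Vector spaces are finite-dimensional over $\C$. Varieties are reduced but may be reducible, and fibers and preimages carry their reduced structure. A polynomial functor is a finite direct sum of Schur functors. We write $P^j$ for its part of degree $j$, and call $P$ \emph{pure} if $P^0=0$. An affine variety is regarded as a closed subset of a constant functor. A \emph{morphism} of closed subsets is a natural family of morphisms of varieties, and it is \emph{dominant} if it is dominant for every $V$.

For $f\colon V\to W$ and $x\in P(V)$ we write $fx$ for $P(f)(x)$. We write $y|_n$ for the image of $y\in P(\C^n\oplus V)$ under the projection to $\C^n$. An injective linear map has a left inverse, so it preserves both membership and non-membership in any closed subset.

\section{Connectivity estimates for generic projections}

We recall Draisma's theorem.

\begin{thm}[\cite{Dra}]\label{noeth}
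The closed subsets of a polynomial functor satisfy the descending chain condition.
\end{thm}

Say that a closed subset $Y\subset P$ is \emph{determined in dimension $k$} if
$$Y(V)=\{x\in P(V): fx\in Y_k\text{ for all } f\colon V\to\C^k\}$$
for all $V$. As $k$ grows, the right-hand sides form a descending chain of closed subsets with intersection $Y$. Hence every $Y$ is determined in some dimension, and then in all larger ones.

\begin{lem}\label{genpos}
Let $Y$ be determined in dimension $k$, let $x\in P(V)\setminus Y(V)$ and let $n\geq k$. Then $\{f\in\Hom(V,\C^n): fx\in Y_n\}$ has codimension at least $n-k+1$.
\end{lem}

\begin{proof}
Suppose that this set has an irreducible component $\Gamma$ of codimension at most $n-k$. Write $f=(f_1,\dots,f_n)$ with $f_j\in V^*$, and let $K_j\subset\C(\Gamma)$ be the field generated over $\C$ by the coordinates of $f_1,\dots,f_j$. The numbers $\dim V-\operatorname{trdeg}(K_j/K_{j-1})$ are nonnegative, and their sum is the codimension of $\Gamma$. So they vanish on some set $J$ of $k$ indices. The coordinates of the $f_j$ with $j\in J$ are then algebraically independent, that is, the projection $\Gamma\to\Hom(V,\C^J)$ is dominant. Every $g$ in its image satisfies $gx\in Y(\C^J)$. This closed condition therefore holds for all $g$, and $x\in Y(V)$, a contradiction.
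\end{proof}

\begin{cor}\label{bad}
Let $X,Y\subset P$ be closed, with $Y$ determined in dimension $k$. For $m\geq n\geq k$, the variety $E=\{y\in X_m\setminus Y_m: y|_n\in Y_n\}$ has dimension at most $\dim X_m-(n-k+1)$.
\end{cor}

\begin{proof}
Consider the pairs $(y,f)$ where $y\in X_m\setminus Y_m$, the map $f\colon\C^m\to\C^n$ is surjective, and $fy\in Y_n$. By Lemma~\ref{genpos} they form a variety of dimension at most $\dim X_m+mn-(n-k+1)$. Its fiber over each surjection $f$ is a $\GL_m$-translate of $E$.
\end{proof}

\begin{prop}\label{conn}
Let $\mathcal Y$ be a finite family of closed subsets of $P$ determined in dimension $k$. Let $X$ be the intersection of an arbitrary closed subset with a Boolean combination of members of $\mathcal Y$. Then $X_n\to X_{n+1}$ is $(2(n-k)+1)$-connected for $n\geq k$.
\end{prop}

\begin{proof}
Let $i\leq 2(n-k)+1$. We must deform a map of pairs $(D^i,S^{i-1})\to(X_{n+1},X_n)$ into $X_n$. By semialgebraic triangulation \cite[\S9.2]{BCR}, both $X_{n+1}$ and $X_n$ are unions of open simplices of one finite simplicial complex. Since $X_n$ is closed in $X_{n+1}$, the pair deformation retracts onto the pair of subcomplexes of the barycentric subdivision spanned by the barycenters that they contain. By cellular approximation, we may assume that the image of our map lies in a compact semialgebraic set $\Sigma\subset X_{n+1}$ of dimension at most $i$.

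Consider the pairs $(x,f)\in\Sigma\times\Hom(\C^{n+1},\C^n)$ such that $x\notin Y_{n+1}$ and $fx\in Y_n$ for some $Y\in\mathcal Y$. By Lemma~\ref{genpos}, they form a semialgebraic set of real dimension at most
$$i+2n(n+1)-2(n-k+1)<2n(n+1).$$
So there is an $f$ which occurs in no such pair and whose restriction to $\C^n$ is invertible. For $x\in\Sigma$, the points $x$ and $fx$ lie in the same members of $\mathcal Y$. Hence $f\Sigma\subset X_n$. After composing with an element of $\GL_n$, we may assume that $f$ is a projection of $\C^{n+1}$ onto $\C^n$. The endomorphisms $f_t=t\cdot\id+(1-t)f$ fix $\C^n$ and are invertible for $0<t\leq1$. They deform $\Sigma$ into $X_n$ inside $X_{n+1}$, relative to $\Sigma\cap X_n$.
\end{proof}

Part (1) of Theorem~\ref{main} follows.

\begin{rmk}
The range is sharp for every $k\geq1$. The noninjective maps in $\Hom(\C^k,V)$ form a closed subset determined in dimension $k$. For its complement, $X_n$ is a Stiefel manifold, with $\pi_{2(n-k)+1}X_n=\Z$ and $\pi_{2(n-k)+1}X_{n+1}=0$.
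\end{rmk}

Call a closed subset $Z\subset P$ \emph{conical} if each $Z(V)$ is stable under the scalar multiplication of the vector space $P(V)$. It then has projectivizations $\PP Z_n\subset\PP(P_n)$.

\begin{prop}\label{lowdeg}
Let $\ell=\ell(P)$ and $i\leq 2(n-\ell)$. For conical closed subsets $D\subset Z\subset P$, the restriction
$$H^i_c(\PP Z_{n+1}\setminus\PP D_{n+1};\Z)\to H^i_c(\PP Z_n\setminus\PP D_n;\Z)$$
is an isomorphism. So is $H^i_c(X_{n+1};\Z)\to H^i_c(X_n;\Z)$ for every locally closed $X\subset P$.
\end{prop}

\begin{proof}
The elements of $P$ killed by all maps to $\C^\ell$ form a subfunctor which vanishes on $\C^\ell$. It is zero, because no simple summand of $P$ vanishes on $\C^\ell$. So $0\subset P$ is determined in dimension $\ell$. By Proposition~\ref{conn}, the inclusion $Z_n\setminus0\to Z_{n+1}\setminus0$ is $(2(n-\ell)+1)$-connected. It is a map of principal $\C^\times$-bundles, so $\PP Z_n\to\PP Z_{n+1}$ has the same connectivity. This applies to $D$ as well. The first claim follows from the five lemma, since $H^*_c(\PP Z_n\setminus\PP D_n)=H^*(\PP Z_n,\PP D_n)$.

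Now let $X=Z\setminus D$ with $D\subset Z$ arbitrary closed subsets. Let $\widetilde Z\subset P\oplus\C$ be the closure of $\{(tz,t): z\in Z,\ t\in\C\}$, and define $\widetilde D$ in the same way. These are conical closed subsets. The space $X_n$ is the complement in $\PP\widetilde Z_n$ of $\PP\widetilde D_n$ and of the hyperplane $t=0$. Since $\ell(P\oplus\C)=\ell$, the first claim applies.
\end{proof}

This gives part (2) of Theorem~\ref{main}.

\section{The local triviality step}

We first describe morphisms of polynomial functors. Let $A$ be pure and let $\sigma\colon A\to P$ be a morphism. By naturality under scalars, its component $\sigma^j\colon A\to P^j$ is weighted homogeneous of degree $j$. It is therefore given by a linear transformation from the degree $j$ part of $\Sym(A)$ to $P^j$. So the morphisms form a finite-dimensional vector space $\Map(A,P)$, and those landing in a closed subset $X$ form a closed subvariety $\Map(A,X)$. For $j\geq1$ we have
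\begin{equation}\label{triang}
\sigma^j(a)=d\sigma(a^j)+(\text{a polynomial in } a^1,\dots,a^{j-1}),
\end{equation}
where $a^i\in A^i$ are the components of $a$, and $d\sigma\colon A\to P$ is the differential at $0$. A morphism $\sigma$ between pure functors is a \emph{submersion} if $d\sigma$ is surjective.

\begin{lem}[compare {\cite[\S6]{BDES}}]\label{linear}
Let $A$ and $Q$ be pure.
\begin{enumerate}
\item A morphism $\sigma\colon A\to Q$ is an isomorphism if and only if $d\sigma$ is. The inverse then depends algebraically on $\sigma$.
\item If $\sigma$ is a submersion, there is a linear map $r\colon A\to Q'$ such that $(\sigma,r)\colon A\to Q\oplus Q'$ is an isomorphism.
\item Let $(\sigma_b)$ be a family of morphisms $A\to Q$ parametrized by a variety $B$. If no $\sigma_b$ is a submersion, then $B\times A_m\to Q_m$ is not dominant for large $m$.
\end{enumerate}
\end{lem}

\begin{proof}
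For (1), use the chain rule in one direction, and solve \eqref{triang} degree by degree in the other. For (2), take a linear retraction onto $Q'=\ker d\sigma$, which exists by semisimplicity, and apply (1).

For (3), fix $b$. Some $Q^j$ has a simple quotient $S$ in which the image of $d\sigma_b$ is zero. By \eqref{triang}, the composite $A\to Q\to S$ factors through $A^{<j}$. So $\sigma_b(A_m)$ has codimension at least $\dim S_m-\dim A^{<j}_m$. This tends to infinity with $m$, because $\dim S_m$ is a polynomial of degree $j$. Only finitely many isomorphism classes of $S$ occur. Hence for large $m$ the codimension exceeds $\dim B$ for all $b$ at once.
\end{proof}

Let $X\subset P$ be closed. For a Zariski open set $B\subset X_k$, put
$$\gen B(V)=\{x\in X(V): fx\in B\text{ for some } f\colon V\to\C^k\}.$$
Its complement in $X$ is a closed subset, which is proper if $B$ is nonempty. For $n\geq k$, surjections are dense in $\Hom(\C^n,\C^k)$. So $\gen B_n$ is the union of the $\GL_n$-translates of $\{y\in X_n:y|_k\in B\}$.

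We call $X$ \emph{irreducible} if all $X(V)$ are irreducible. If $X_k$ contains disjoint nonempty open sets $B$ and $B'$, then $\gen B$ and $\gen{B'}$ are disjoint, because $\Hom(V,\C^k)$ is irreducible. In that case $X$ is a union of two proper closed subsets. By Theorem~\ref{noeth}, every closed subset is thus a finite union of irreducible components.

\begin{thm}[shift theorem, {\cite[Theorem 5.1]{BDES}}]\label{shift}
Let $X$ be a nonempty closed subset. There are $k\geq0$, a nonempty affine open set $B\subset X_k$, a pure polynomial functor $Q$ and an isomorphism
$$\{y\in X(\C^k\oplus V): y|_k\in B\}\cong B\times Q(V)$$
over $B$, natural in $V$.
\end{thm}

We may shrink $B$ in this statement. We may also increase $k$, replacing $B$ by its preimage.

\begin{defn}
Let $P^{[n]}$ be the pure functor $V\mapsto\ker(P(\C^n\oplus V)\to P_n)$. The \emph{space of extensions} of a point $x\in X_n$ is
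$$C_x(V)=\{y\in X(\C^n\oplus V): y|_n=x\}.$$
Subtracting $x$, we view it as a closed subset of $P^{[n]}$. We say that $x$ is \emph{free} if $C_x$ is isomorphic to a pure polynomial functor.
\end{defn}

Freeness is inherited by extensions and by their translates. Indeed, if $x\in X_k$ has $C_x\cong Q$, and if $y\in X_n$ and $g\in\GL_n$ satisfy $(gy)|_k=x$, then $C_y\cong C_{gy}\cong Q^{[n-k]}$.

If $X$ is irreducible, Theorem~\ref{shift} gives $\dim X_n=\dim B+\dim Q_{n-k}$ for $n\geq k$. So for every nonempty closed $X$, the function $\dim X_n$ agrees for large $n$ with a polynomial $\delta_X(n)$. In the irreducible case, each $x\in\gen B_n$ with $n\geq k$ satisfies
\begin{equation}\label{free}
x\text{ is free, and }\dim C_x(\C^m)=\delta_X(n+m)-\delta_X(n)\text{ for all }m\geq0.
\end{equation}
For any $X$, condition \eqref{free} is again inherited by extensions and their translates.

Call a closed subset $Y\subset X$ \emph{small} if there is a $c$ with $\dim Y_n\leq\dim X_n-n+c$ for all large $n$. If $Y$ is not small, then $\delta_X-\delta_Y$ is constant, because this polynomial takes nonnegative integer values at large integers.

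\begin{prop}\label{small}
Every nonempty closed subset $X$ has a small closed subset $Y$ such that, for all large $n$, every $x\in X_n\setminus Y_n$ satisfies \eqref{free}.
\end{prop}

\begin{proof}
Write $\delta=\delta_X$. If a point lies outside the small components of $X$, so do all its extensions. We can add these components to $Y$ at the end, so we assume that no component of $X$ is small.

By Theorem~\ref{noeth}, there is a minimal closed subset $Y\subset X$ such that \eqref{free} holds on $X_n\setminus Y_n$ for all large $n$. Suppose that some component $Z$ of $Y$ is not small. Let $Z$ be determined in dimension $k$, take $n$ large, and put
$$E=\{y\in X_{n+k}\setminus Z_{n+k}: y|_n\in Z_n\}.$$
By Corollary~\ref{bad}, $\dim E\leq\delta(n+k)-(n-k+1)$. A point $y\in E$ lies on some component $X'$ of $X$, and $\delta-\delta_{X'}$ is constant. So the fiber of $X'_{n+k}\to X'_n$ through $y$ has dimension at least $\delta(n+k)-\delta(n)$ at $y$. Near $y$, this fiber is contained in $E$. It follows that the image of $E$ in $Z_n$ has dimension at most $\delta(n)-(n-k+1)$. Since $\delta-\delta_Z$ is constant, this is less than $\dim Z_n$ for large $n$.

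Fix such an $n$, large enough for Theorem~\ref{shift} applied to $Z$. Choose a nonempty open set $B\subset Z_n$ which misses the image of $E$ and whose points satisfy \eqref{free} as points of $Z$. We claim that every extension $y\in X(\C^n\oplus V)$ of a point $x\in B$ lies in $Z$. Otherwise $fy\notin Z_k$ for some $f\colon\C^n\oplus V\to\C^k$. The map $f$ factors through $\id\oplus f|_V\colon\C^n\oplus V\to\C^{n+k}$. So $(\id\oplus f|_V)y$ is a point of $E$ over $x$, which is impossible.

The points of $B$ therefore satisfy \eqref{free} as points of $X$. So do the points of $\gen B\subset Z$ in all dimensions at least $n$. We can thus replace the component $Z$ of $Y$ by $Z\setminus\gen B$, which contradicts minimality.
\end{proof}

We now show that the fibers fit together. The scheme-theoretic fibers may be nonreduced, so the statement is a topological one.

\begin{prop}\label{bundle}
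Let $Y\subset X$ be as in Proposition~\ref{small} and let $n$ be large. Over $X_n\setminus Y_n$, the projection $\pi\colon X_{n+1}\to X_n$ is an oriented topological fiber bundle with fiber $\C^{\delta_X(n+1)-\delta_X(n)}$.
\end{prop}

\begin{proof}
Fix $x\in X_n\setminus Y_n$ and an isomorphism $\iota\colon Q\to C_x\subset P^{[n]}$. It is a closed immersion into $P^{[n]}$, so $d\iota$ has a linear left inverse $r\colon P^{[n]}\to Q$. By Lemma~\ref{linear}(1), $r\iota$ is an isomorphism. So $x$ belongs to
$$N=\{x'\in X_n\setminus Y_n: C_{x'}\cap\ker r=0\}.$$

For a given $V$, choose norms on the homogeneous parts of $P^{[n]}(V)$ and $Q(V)$, and put $\|v\|=\sum_j|v^j|^{1/j}$. A scalar $t>0$ acting on $V$ multiplies $\|v\|$ by $t$, commutes with $r$, and preserves each $C_{x'}(V)$. The subset $0\subset P^{[n]}$ is determined in some dimension $l$. So $x'\in N$ if and only if $r$ has no zero on $\{v\in C_{x'}(\C^l):\|v\|=1\}$. The sphere $\|v\|=1$ is compact, so $N$ is open in the Euclidean topology. For the same reason, given $V$ and a compact set $N'\subset N$, there is an $\varepsilon>0$ such that
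\begin{equation}\label{proper}
\|rv\|\geq\varepsilon\|v\|\qquad\text{for all } x'\in N'\text{ and } v\in C_{x'}(V).
\end{equation}

Let $x'\in N$. By \eqref{proper}, the map of affine varieties $r\colon C_{x'}(V)\to Q(V)$ has compact, hence finite, fibers. Both sides have the same dimension by \eqref{free}, so the map is dominant for every $V$. As $x'$ is free, Lemma~\ref{linear}(3) shows that $r\colon C_{x'}\to Q$ is a submersion. By equality of dimensions and Lemma~\ref{linear}(1), it is an isomorphism.

Hence $(\pi,r)\colon\pi^{-1}(N)\to N\times Q(\C)$ is a continuous bijection. It is proper by \eqref{proper}, so it is a homeomorphism. These trivializations are algebraic isomorphisms on each fiber, so they respect the complex orientations.
\end{proof}

\section{From local structure to cohomology}

\subsection{Stability near the top degree}
Let $X=Z\setminus D$ be nonempty and locally closed. We may assume that no component of $Z$ lies in $D$. Then $\dim X_n=\delta_Z(n)$ for large $n$, and we write $\delta=\delta_Z$. Let $Y\subset Z$ be given by Proposition~\ref{small}, and put
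$$U=Z\setminus(Y\cup D),\qquad U'_{n+1}=\{y\in Z_{n+1}: y|_n\in U_n\}\subset U_{n+1}.$$
For large $n$ we obtain a diagram
$$X_n\ \supset\ U_n\ \xleftarrow{\ \pi\ }\ U'_{n+1}\ \subset\ X_{n+1}$$
in which the inclusions are open. By Proposition~\ref{bundle}, $\pi$ is an oriented bundle with fiber $\C^{\delta(n+1)-\delta(n)}$. Since $Y$ is small, Corollary~\ref{bad} applied to $Y\cup D$ gives a constant $c$ such that, for large $n$,
$$\dim(X_n\setminus U_n)<\delta(n)-(n-c),\qquad \dim(X_{n+1}\setminus U'_{n+1})<\delta(n+1)-(n-c).$$
A variety of dimension $m$ has no compactly supported cohomology above degree $2m$. For $i\leq2(n-c)$, the long exact sequences of the two open inclusions and the Thom isomorphism therefore give
$$H_c^{2\delta(n)-i}(X_n)\cong H_c^{2\delta(n)-i}(U_n)\cong H_c^{2\delta(n+1)-i}(U'_{n+1})\cong H_c^{2\delta(n+1)-i}(X_{n+1}).$$

Suppose that $Z$ is irreducible. We use two standard properties of intersection cohomology \cite{GM}. By the cosupport condition, removing a closed subvariety of codimension greater than $i$ does not change $IH^i$. By topological invariance, the intersection complex of $U'_{n+1}$ is the pullback of that of $U_n$, both being normalized to start in degree $0$. The fibers of $\pi$ are contractible, so the same diagram gives $IH^i(X_n;\Q)\cong IH^i(X_{n+1};\Q)$ for $i\leq n-c$.

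After increasing $c$ to exclude small values of $n$, we obtain part (3) of Theorem~\ref{main}.

\subsection{The generic stratum as a quotient}\label{quot}
Following \cite{BDES}, the \emph{magnitude} $|A|$ of a pure functor is the sequence whose $j$-th term is the number of simple summands of $A^j$. Two magnitudes are compared at the largest index where they differ, and this is a well-order.

A \emph{parametrization} of an irreducible closed subset $X$ is a dominant morphism $B\times A\to X$, with $B$ an affine variety and $A$ pure. Theorem~\ref{shift} provides one, namely $B\times Q(V)\subset X(\C^k\oplus V)\to X(V)$. Let $\magn(X)$ be the least value of $|A|$ over all parametrizations. The next lemma is a form of the embedding theorem of \cite{Dra,BDES}.

\begin{lem}\label{drop}
Let $B$ be an affine variety, $A$ a pure functor, and $Z\subset B\times A$ an irreducible closed subset. Then $Z=Z_0\times A$ or $\magn(Z)<|A|$.
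\end{lem}

\begin{proof}
We argue by induction on $|A|$, and may assume that $B=Z_0$ and $Z\neq B\times A$. Let $j\geq1$ be minimal such that the closure $Z'$ of the image of $Z$ in $B\times A^{\leq j}$ is a proper subset. Apply Theorem~\ref{shift} to $Z'$ to get $B'\subset Z'_k$ and $Q$. For $x\in B'$, the closed immersion $Q\cong C_x\subset(A^{\leq j})^{[k]}$ has injective differential. So $Q$ has degree at most $j$, and $Q^j$ embeds in $A^j$.

Suppose that $Q^j\cong A^j$. By \eqref{triang}, each $C_x(V)$ with $x\in B'$ is then stable under translation by $A^j(V)$. By density, so is $Z'(\C^k\oplus V)$. For $\dim V\geq j$, the $\GL(\C^k\oplus V)$-translates of $A^j(V)$ span $A^j(\C^k\oplus V)$. Hence $Z'$ is the product of $A^j$ with a closed subset of $B\times A^{<j}$. By minimality of $j$ this subset is everything, which contradicts the choice of $Z'$.

So $A'=Q\oplus A^{>j}$ satisfies $|A'|<|A|$. The maps $B'\times Q\to Z'$ and $Z\to Z'$ are dominant, so the preimage of $Z$ under $B'\times A'\to Z'\times A^{>j}$ dominates $Z$. One of its components does too. By induction, this component has a parametrization of magnitude at most $|A'|$, and hence so does $Z$.
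\end{proof}

For the rest of this subsection, fix an irreducible closed subset $X$ and a pure functor $A$ which occurs in a parametrization of least magnitude. Put
$$M=\Map(A,X),\qquad G=\Aut(A),\qquad \phi\colon M\times A\to X,\quad \phi(b,a)=b(a).$$
The morphism $\phi$ is dominant, and it is invariant under the action $g(b,a)=(bg^{-1},ga)$ of $G$. By Lemma~\ref{linear}(1), the variety $G$ is the product of an affine space and $\prod_\lambda\GL_{m_\lambda}$, where the $m_\lambda$ are the multiplicities of the simple summands of $A$. By Lemma~\ref{drop} and the minimality of $A$,
\begin{equation}\label{star}
\text{an irreducible closed subset of $M\times A$ dominating $X$ has the form $M'\times A$.}
\end{equation}

A point $w\in M\times A_n$ has $C_w=A^{[n]}$. Call $w$ \emph{good} if $\phi(w)$ is free and $C_w\to C_{\phi(w)}$ is a submersion. By Lemma~\ref{linear}(2), this map is then isomorphic to a linear projection. So extensions of good points, and their translates, are good.

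\begin{lem}\label{goodlocus}
There is a proper closed subset $Y\subset X$ with the following properties.
\begin{enumerate}
\item For large $n$, every $w\in M\times A_n$ with $\phi(w)\notin Y_n$ is good.
\item If $b\in M$ and $\sigma\in\Map(A,A)\setminus G$, then the image of $b\sigma$ lies in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z\subset M\times A$ be a minimal closed subset such that all points outside $Z_n$ are good for large $n$. Suppose that a component of $Z$ dominates $X$. By \eqref{star} it has the form $M'\times A$. Take $B\subset X_k$ and $Q$ from Theorem~\ref{shift}, and let $B'$ be the preimage of $B$ in $M'\times A_k$. The induced morphism $B'\times A^{[k]}\to B\times Q$ is dominant. By Lemma~\ref{linear}(3), some point of $B'$ is good. Being a submersion is an open condition, so the good points of $B'$ form a nonempty open set $B''$. We can then replace the component $M'\times A$ by the complement of $\gen{B''}$ in it, contradicting minimality. So no component of $Z$ dominates $X$.

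Let $A'\subset A$ be the closure of the union of the images of the noninvertible endomorphisms of $A$. None of these is a submersion, so $A'\neq A$ by Lemma~\ref{linear}(3). By \eqref{star}, no component of $M\times A'$ dominates $X$. We take for $Y$ the closure of $\phi(Z\cup(M\times A'))$.
\end{proof}

Choose $k$ large and a nonempty open set $B\subset X_k\setminus Y_k$ which lies in the image of $\phi$, and over which Theorem~\ref{shift} holds with some functor $Q$. Put $\widetilde B=\phi^{-1}(B)\subset M\times A_k$. All points of $\widetilde B$ are good, so $\phi$ gives an algebraic family of submersions $\phi_w\colon A^{[k]}\to Q$ for $w\in\widetilde B$. Write $A^{[k]}\cong Q\oplus Q'$. If a linear map $r$ makes $(\phi_w,r)$ an isomorphism at one point $w$, it does so on a Zariski neighborhood of $w$. Hence
\begin{equation}\label{dagger}
\widetilde B\times A^{[k]}\to\widetilde B\times Q\ \text{ is, Zariski locally on $\widetilde B$, a projection with fiber $Q'$.}
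\end{equation}
These properties, and Lemma~\ref{goodlocus}(2), remain true after any extension of the ground field.

\begin{lem}\label{fiber}
Let $K$ be a field containing $\C$, let $x\in B(K)$, and let $F$ be the fiber of $\widetilde B\to B$ over $x$. Then there is a $G$-equivariant morphism $G\times\mathbb A^N_K\to F$, for some $N$, which is a Zariski locally trivial fibration with an affine space as fiber. Here $G$ acts on the source by translation on the first factor.
\end{lem}

\begin{proof}
Let $T(V)=\Hom(\C^k,V)$ and $\widehat A=T\oplus A$. Write $\iota\colon A\to\widehat A$ for the inclusion and $p\colon\widehat A\to A$ for the projection. For any closed subset $Z$, morphisms $\psi\colon\widehat A\to Z$ correspond to morphisms $\psi^\sharp\colon A\to Z(\C^k\oplus-)$, through the mutually inverse formulas
$$\psi^\sharp(a)=\psi(i_1,i_2a),\qquad \psi(u,a)=(u,\id_V)\,\psi^\sharp(a).$$
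Here $i_1$ and $i_2$ are the inclusions of the two summands of $\C^k\oplus V$, and $(u,\id_V)$ maps $\C^k\oplus V$ to $V$. Since $A$ is pure, $\psi^\sharp(a)|_k$ is a constant $z\in Z_k$, which we call the base point of $\psi$. Thus the morphisms with base point $z$ are the elements of $\Map(A,C_z)$. In particular, the morphisms $\xi\colon\widehat A\to X$ with base point $x$ form the affine space $\Map(A,Q)$ over $K$.

For such a $\xi$ defined over $K$, put
$$\widehat F=\{(b,\sigma)\in M\times\Map(\widehat A,A): b\sigma=\xi\},$$
with the action $g(b,\sigma)=(bg^{-1},g\sigma)$. Taking the base point of $\sigma$ defines an equivariant map $\widehat F\to F$. Under the correspondence above, $\widehat F$ consists of the pairs $(w,\tau)\in F\times\Map(A,A^{[k]})$ with $\phi_w\tau=\xi$. By \eqref{dagger}, the map $\widehat F\to F$ is Zariski locally trivial with fiber $\Map(A,Q')$. It remains to find $\xi$ with $\widehat F\cong G\times\mathbb A^N_K$.

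\emph{Choice of $\xi$.} Fix a point $(b_0,a_0)\in F(\overline K)$. In the affine space of morphisms $\sigma\colon\widehat A\to A$ with base point $a_0$, the condition $\sigma\iota\in G$ is open. It is satisfied by $\sigma(u,a)=ua_0+a$. By \eqref{dagger}, the map $\sigma\mapsto b_0\sigma$ sends this affine space onto $\Map(A,Q)_{\overline K}$. So the image of the open set contains a dense open set, and hence a $K$-point, as $K$ is infinite. We take this point as $\xi$, and write $\xi=b_0\sigma_0$ over $\overline K$, with $\sigma_0\iota\in G$.

\emph{Splitting off $G$.} Put $\beta=\xi\iota\in M(K)$ and
$$S=\{\sigma\in\Map(\widehat A,A):\sigma\iota=\id,\ \beta\sigma=\xi\}.$$
This $K$-variety has the $\overline K$-point $(\sigma_0\iota)^{-1}\sigma_0$. In particular $\xi$ factors through $\beta$ over $\overline K$. So the image of $\beta$ contains $x$, and does not lie in $Y$. Any point $(b,\sigma)$ of $\widehat F$ satisfies $b(\sigma\iota)=\beta$, so $\sigma\iota\in G$ by Lemma~\ref{goodlocus}(2). Therefore
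$$G\times S\to\widehat F,\qquad(g,\sigma)\mapsto(\beta g^{-1},g\sigma)$$
is an equivariant isomorphism, with inverse $(b,\sigma)\mapsto(\sigma\iota,(\sigma\iota)^{-1}\sigma)$.

\emph{The variety $S$ is an affine space.} Let $H$ be the set of endomorphisms $h$ of $\widehat A$ which leave the component in $T$ unchanged and satisfy $h\iota=\iota$. Order the summands of $\widehat A$ as $T,A^1,A^2,\dots$. By \eqref{triang}, each $h\in H$ adds to every component a polynomial in the earlier ones. So $H$ is a unipotent algebraic group. The map $h\mapsto ph$ identifies $S$ with $\{h\in H:\beta ph=\xi\}$. Since $S$ is nonempty, it is a torsor under the unipotent $K$-group $\{h\in H:\beta ph=\beta p\}$. In characteristic zero such a group is an iterated extension of additive groups. Its torsors are therefore trivial, and they are affine spaces.
\end{proof}

For $K=\C$, the lemma shows that $F$ is smooth and connected, and that the orbit maps $G\to F$ are homotopy equivalences. We now shrink $B$ so that it is smooth and $\widetilde B\to B$ is flat with reduced scheme-theoretic fibers, which is possible in characteristic zero. Then $\widetilde B\to B$ is smooth, of some relative dimension $e_0$. Every morphism of complex varieties is a topological fiber bundle over a dense Zariski open set \cite[Corollaire 5.1]{Ver}, so we may assume this as well. Put
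$$U=\gen B\subset X,\qquad W=\phi^{-1}(U)\subset M\times A.$$

\begin{prop}\label{quotient}
For $n\geq k$, the varieties $U_n$ and $W_n$ are smooth, and $\phi$ induces a weak equivalence from the homotopy quotient $(W_n)_{hG}$ to $U_n$. Moreover, in $\mathcal R$,
$$[W_n]=[U_n]\,[G]\,\LL^{e(n)},\qquad e(n)=e_0-\dim G+\dim Q'_{n-k}.$$
\end{prop}

\begin{proof}
The variety $U_n$ is covered by finitely many $\GL_n$-translates of $O=B\times Q_{n-k}$, and $\phi$ commutes with $\GL_n$. Over $O$, the map $\phi$ is the composite of the $G$-equivariant maps
$$\widetilde B\times A^{[k]}_{n-k}\longrightarrow\widetilde B\times Q_{n-k}\longrightarrow B\times Q_{n-k}.$$
By \eqref{dagger}, the first is Zariski locally trivial with fiber $Q'_{n-k}$. The second is smooth and is a topological fiber bundle. So $U_n$ and $W_n$ are smooth, and $W_n\to U_n$ is a Serre fibration. The orbit maps from $G$ to its fibers are equivalences, which gives the claim about $(W_n)_{hG}$.

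Let $O'\subset O$ be an irreducible subvariety, and apply Lemma~\ref{fiber} to its function field. The fibration given by the lemma and its local trivializations spread out over a dense open set $O''\subset O'$. Hence the preimage of $O''$ in $\widetilde B\times Q_{n-k}$ has class $[O''][G]\LL^{e_0-\dim G}$, where the exponent is found by comparing dimensions. By noetherian induction, every subvariety $O'\subset O$ satisfies $[\phi^{-1}(O')]=[O'][G]\LL^{e(n)}$. We conclude by partitioning $U_n$ into subvarieties, each contained in a translate of $O$.
\end{proof}

This also identifies the stable homotopy type of $U$ with that of a quotient stack of finite type. Let $M^\circ\subset M$ be the open set of those $b$ for which $b(A_k)$ meets $B$.

\begin{cor}
There is a weak equivalence $\hocolim_n U_n\simeq(M^\circ)_{hG}$.
\end{cor}

\begin{proof}
By Proposition~\ref{quotient}, it suffices to show that the equivariant projection $\hocolim_n W_n\to M^\circ$ is a weak equivalence. Finitely many of the open sets $\{b: b(a)\in B\}$, with $a\in A_k$, cover $M^\circ$. Place the corresponding points $a$ in disjoint blocks of coordinates, and let $a^*\in A_m$ be their sum. Then $b\mapsto(b,a^*)$ is a section of $W_m\to M^\circ$. Now place $a^*$ in the last $m$ coordinates of $\C^{n+m}$. For $(b,a)\in W_n$, the paths $(b,a+ta^*)$ and $(b,ta+a^*)$, $0\leq t\leq 1$, stay in $W_{n+m}$, since they project to $(b,a)$ and $(b,a^*)$ respectively. So $W_n\to W_{n+m}$ is homotopic over $M^\circ$ to the projection followed by a section, and the claim follows.
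\end{proof}

For example, for quadratic forms of rank at most $r$ we have $A(V)=V^{\oplus r}$ and $G=\GL_r$. The variety $M^\circ$ consists of the nondegenerate forms on $\C^r$, and we recover the classifying space $BO(r)$.

\subsection{Motivic classes and Betti numbers}
Write $b_c(-)$ for the supremum, over all fields $\mathbb F$, of the total dimension of $H^*_c(-;\mathbb F)$. It is finite for every variety. Call a locally closed subset \emph{tame} if it satisfies the conclusions of parts (4) and (5) of Theorem~\ref{main}. Let $D\subset Z$ be closed subsets. If two of $D$, $Z$ and $Z\setminus D$ are tame, then so is the third, by additivity of classes and by the long exact sequence for $H^*_c$.

\begin{prop}\label{tame}
Every closed subset $X$ of a polynomial functor $P$ is tame.
\end{prop}

\begin{proof}
We use induction on the magnitude of $P^{>0}$ and, for fixed $P$, noetherian induction on $X$. So all proper closed subsets of $X$ are tame, and we may assume that $X$ is nonempty. If $X=X'\cup X''$ with $X'$ and $X''$ proper, then $X\setminus X'=X''\setminus(X'\cap X'')$ is tame, and so is $X$. If $X=X_0\times P^{>0}$, then $[X_n]=[X_0]\LL^{\dim P^{>0}_n}$ and $b_c(X_n)=b_c(X_0)$.

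By Lemma~\ref{drop}, we are left with the case where $X$ is irreducible and $\magn(X)<|P^{>0}|$. Take $A$, $G$, $U$ and $W$ as in Section~\ref{quot}. Then $W$ is a difference of closed subsets of the polynomial functor $\Map(A,P)\oplus A$, whose first summand is constant. Since $|A|<|P^{>0}|$, the subset $W$ is tame.

The class $[G]$ is a product of powers of $\LL$ and of factors $\LL^i-1$, so it is invertible in $\mathcal R$. By Proposition~\ref{quotient},
$$[U_n]=[G]^{-1}\LL^{-e(n)}[W_n]$$
has the required form, because $e(n)$ is an integer-valued polynomial.

For the Betti numbers, consider the Serre spectral sequence of $W_n\to(W_n)_{hG}\to BG$. The group $G$ is connected, and $H^*(BG;\mathbb F)$ is a polynomial ring on $t=\sum_\lambda m_\lambda$ generators of positive even degree. Only total degrees at most $2\dim X_n$ contribute to $H^*(U_n;\mathbb F)$. As $U_n$ and $W_n$ are smooth, Poincar\'e duality shows that their ordinary and compactly supported cohomology have the same total dimension. We get
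$$b_c(U_n)\leq(\dim X_n+1)^t\,b_c(W_n)$$
for $n\geq k$. So $U$ is tame. Its complement is a proper closed subset of $X$, so $X$ is tame.
\end{proof}

It follows that all locally closed subsets are tame. A constructible subset is a finite disjoint union of locally closed ones, so parts (4) and (5) of Theorem~\ref{main} are proved. We record the analogue of Hyde's theorem \cite{Hyd} that follows from part (4).

\begin{cor}\label{hodge}
Let $X$ be constructible. As $n\to\infty$, the Hodge--Deligne polynomials $E(X_n)\in\Z[u,v]$ converge coefficientwise to the power series of a rational function.
\end{cor}

\begin{proof}
For large $n$ we have $E(X_n)=\sum_j r_j\,(uv)^{p_j(n)}$, where the $r_j$ are rational functions which can be expanded in $\Z[[u,v]][(uv)^{-1}]$. After grouping terms, we may assume that the $r_j$ are nonzero and that no two $p_j$ differ by a constant. For the $p_j$ which is eventually smallest, the terms of lowest total degree in $r_j(uv)^{p_j(n)}$ are not cancelled when $n$ is large. Since $E(X_n)$ is a polynomial, this $p_j$ is bounded below. So at most one $p_j$ is constant, and all the others tend to $+\infty$.
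\end{proof}

\subsection*{Open questions}
\begin{enumerate}
\item Does the formula of part (4) have a counterpart for Poincar\'e polynomials? In particular, do the stable Betti numbers in parts (1) to (3) have rational generating functions? Our induction does not control the connecting maps between strata.
\item How do the constants in parts (3) and (5) grow with $d$ and $r$ for the forms of degree $d$ and border strength $r$?
\item Is there an exact formula as in part (4) for point counts over finite fields of any characteristic? Our proof uses characteristic zero through semisimplicity, the shift theorem and the structure of unipotent groups.
\end{enumerate}

\section{Stability for spaces of polynomials and tensors}

The \emph{strength} of a form of degree $d\geq2$ is the least number of reducible forms with that sum. Its \emph{Waring rank} is defined in the same way with $d$-th powers of linear forms. The \emph{rank} of a tensor in $V^{\otimes d}$ is the least number of pure tensors with that sum. Its \emph{partition rank} is defined with products of two tensors in complementary nonempty sets of factors, and its \emph{slice rank} by requiring one of these sets to be a singleton. Each of these five invariants has a \emph{border} version, obtained by replacing the locus where it is at most $r$ by its closure.

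\begin{cor}
Fix $d\geq2$ and $r\geq0$. Let $X_n$ be the set of forms of degree $d$ in $n$ variables, or of tensors in $(\C^n)^{\otimes d}$, on which one of these five invariants equals $r$. Then the homotopy groups and the integral homology of $X_n$ stabilize with slope $2$, and $[X_n]$ is given by a formula as in part (4) of Theorem~\ref{main}. For the border versions, all five parts of the theorem apply.
\end{cor}

\begin{proof}
The locus where the invariant is at most $r$ is a finite union of images of morphisms from polynomial functors to $\Sym^d$ or to $V\mapsto V^{\otimes d}$. The image of such a morphism is constructible, by Chevalley's theorem for $\GL$-varieties \cite[Theorem 7.13]{BDES}. That theorem is stated in infinite dimension. It applies to each $\C^n$ because a point of $P_n$ with a preimage in infinite dimension has one in dimension $n$, by projection. So $X$ is constructible. For the border versions, $X$ is a difference of two closed subsets.
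\end{proof}

In particular, for every $r$, the $i$-th homotopy group of the space of tensors of rank $r$ in $(\C^n)^{\otimes d}$, or of forms of Waring rank $r$, is independent of $n$ for large $n$. This reduces the question of \cite{CLQY} for these spaces to finitely many values of $n$ in each degree. We do not compute the stable groups.

Finally, let $\mathrm{Irr}_{d,n}$ be the space of irreducible complex polynomials of total degree $d$ in $n$ variables, up to scalars. Chen \cite[Theorem 1.2]{Che} proved that its rational compactly supported cohomology is stable in degrees $i<\frac{2n}{d-1}-\frac{(d-2)(d-3)}{2}-1$, for $n,d>1$. We obtain an integral range which does not depend on $d$.

\begin{cor}
For all $d\geq1$, the restriction $H^i_c(\mathrm{Irr}_{d,n+1};\Z)\to H^i_c(\mathrm{Irr}_{d,n};\Z)$ is an isomorphism for $i\leq2n-2$.
\end{cor}

\begin{proof}
Let $P=\bigoplus_{j\leq d}\Sym^j$, so that $\ell(P)=1$. Let $D\subset P$ consist of the polynomials of degree less than $d$, together with the products $gh$ where $\deg g\leq a$ and $\deg h\leq d-a$ for some $0<a<d$. Multiplication induces proper maps between projective spaces, so $D$ is a conical closed subset. We have $\mathrm{Irr}_{d,n}=\PP P_n\setminus\PP D_n$, and Proposition~\ref{lowdeg} applies.
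\end{proof}

\end{document}
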